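\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{thmmain}{Main Theorem}
\newtheorem*{thmapprox}{Approximation Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pst}{\mathbf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\Dsp}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\Rate}{\mathcal{I}}
\newcommand{\JV}{\mathcal{I}_{\mathrm{JV}}}
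\newcommand{\Rlow}{\underline{\mathcal{I}}}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[The Jensen--Varadhan large deviation principle]{The Jensen--Varadhan large deviation principle\\ for asymmetric exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the large deviation principle proposed by Jensen and Varadhan for exclusion under hyperbolic scaling. The rate of every weak solution of Burgers equation is the positive part of its entropy production. The result holds for all aperiodic jump kernels on $\Z$ with a finite first moment and a nonzero drift. For the TASEP, it shows that the relaxed rate function of Quastel and Tsai equals the Jensen--Varadhan functional. The proof uses no exact formulas.
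\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Under hyperbolic scaling, the density of an asymmetric exclusion process converges to the entropy solution of the inviscid Burgers equation \cite{Rez91}. The equation has many other weak solutions, and the particle system can follow some of them with a probability that is exponentially small in the scaling parameter $N$. For the Totally Asymmetric Simple Exclusion Process (TASEP), Jensen \cite{Jen00} and Varadhan \cite{Var04} proposed that the exponential rate is the positive part of the production of the Bernoulli entropy. They proved the upper bound, and they proved the lower bound for particular solutions. Vilensky \cite{Vil08} extended the lower bound to piecewise $C^1$ solutions. A similar gap between the two bounds occurs for viscous and stochastic conservation laws \cite{BBMN10,Mar10}.

Quastel and Tsai \cite{QT21} obtained a full Large Deviation Principle (LDP) for the TASEP from a determinantal formula for its transition probabilities. Their rate function is a relaxation, namely the liminf of the Jensen--Varadhan functional along what they call elementary solutions. They identify it with the Jensen--Varadhan functional on those solutions. To identify the two everywhere, one must approximate a general weak solution together with its entropy production. Das and Tsai \cite{DT24} single this out as a major open problem.

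The difficulty is that a weak solution with finite entropy production need not have bounded variation. Its structure has been studied in \cite{DOW03,LO18,CLM21,AMT26}, and Marconi \cite{Mar22} proved that the entropy production is carried by countably many Lipschitz curves. That theorem assumes that \emph{every} convex entropy has finite production, whereas the Jensen--Varadhan functional controls only one. There is also a probabilistic difficulty, since the formula used in \cite{QT21} is specific to the TASEP. For the nearest-neighbor Asymmetric Simple Exclusion Process (ASEP), Das and Zhu \cite{DZ22} used a different exact formula to obtain the one-point rate at the origin under the step initial condition.

In this paper we prove the LDP with the Jensen--Varadhan functional itself as the rate function. We do so for every translation-invariant exclusion process on $\Z$ whose jump kernel is aperiodic, has a finite first moment, and has a nonzero drift. To our knowledge, the identification of the rate function is new for the TASEP, and the process-level LDP is new for every other kernel, including the ASEP.

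The proof examines a height function in small spacetime boxes. Call a box bad if the height function disobeys the Hopf--Lax formula there by a fixed fraction of the size of the box. If either the entropy production or the probabilistic cost is finite, then disjoint bad boxes have bounded total size. The errors made in these boxes add up only along Lipschitz chains of boxes, and such chains converge to Lipschitz curves. It therefore suffices to understand the solution near \emph{one} Lipschitz curve, where a blow-up shows that almost all bad boxes contain a straight antishock. We compute the probability of a straight antishock by time reversal, and we assemble the boxes using a superexponential stability estimate for the basic coupling.

Several ingredients come from earlier work. The level-set argument in Lemma~\ref{l.defect} is that of De Lellis, Otto, and Westdickenberg \cite{DOW04}, and the lemma is a qualitative version, for the Bernoulli entropy, of an estimate of Lamy and Otto \cite{LO18}. The classification of blow-ups follows the general strategy of \cite{DOW03}. The stability estimate strengthens the macroscopic stability of Bramson and Mountford \cite{BM02}, which was extended to infinite range in \cite{MRS10}. Its proof uses Liggett's annihilation of discrepancies \cite[Chapter~VIII]{Lig85}. Time reversal is a familiar way to find the cost of an antishock; see \cite{BCM10} and \cite[Section~2.5]{QT21}.

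Finally, we mention the metric-level LDPs for the directed landscape \cite{DDV24} and for first and last passage percolation \cite{Ver24,Aga25}. Our construction is inspired by their picture of a deviation planted along curves. Those works exploit the variational structure of a random metric, which general exclusion processes lack.

\subsection*{Outline}
Section~\ref{s.results} introduces the main objects and states the results. Sections~\ref{s.blowup}--\ref{s.skeleton} are deterministic and treat weak solutions. Sections~\ref{s.stability}--\ref{s.box} treat the particle system in a single box and do not depend on the deterministic part. Section~\ref{s.main} combines the two parts. Appendix~\ref{s.hydro} proves the hydrodynamic limit in the form that we need.

\section{Overview and results}\label{s.results}

\subsection{Exclusion and the height function}
Fix a kernel $q:\Z\setminus\{0\}\to[0,\infty)$ such that
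\begin{equation}\label{e.kernel}
\sum_z |z|\,q(z)<\infty,\qquad \sum_z z\,q(z)=1,\qquad \gcd\{z:q(z)>0\}=1.
\end{equation}
Each ordered pair of sites $(x,y)$ carries an independent Poisson clock of rate $q(y-x)$. When the clock rings, a particle at $x$ moves to $y$ if $y$ is empty. We write $\eta(t,x)=1$ for a particle and $\eta(t,x)=-1$ for a hole. The TASEP is the case where $q$ is supported on $\{1\}$.

Say that the clock $(x,y)$ \textbf{spans} $j\in\Z$ if $\min\{x,y\}<j\le\max\{x,y\}$. The height function satisfies $\hh(t,x+1)-\hh(t,x)=\eta(t,x)$ and is linear between integers. A jump to the right lowers it by $2$ at each spanned point, and a jump to the left raises it by $2$. The value $\hh(0,0)$ is arbitrary. For real $N\geq1$, put $\hh_N(t,x):=\frac1N\hh(Nt,Nx)$.

The first condition in \eqref{e.kernel} says that the clocks spanning a point have finite total rate. The second normalizes a nonzero drift by a reflection and a time change. The third cannot be dropped: if the gcd is $d>1$, the configuration occupying $d\Z$ never moves, and even the hydrodynamic limit fails.

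We use the topology of \cite{QT21}. Let $\Lip$ be the set of $1$-Lipschitz functions on $\R$, with the metric $\dist(f,f'):=\sum_{j\geq1}2^{-j}\sup_{[-j,j]}|f-f'|$. Fix $T>0$. Let $\Dsp$ be the space of c\`adl\`ag paths $[0,T]\to\Lip$, with the metric $\dist_T(h,h'):=\sup_t\dist(h(t),h'(t))$.

\subsection{Burgers equation and entropy production}
A \textbf{weak solution} is a Lipschitz function $h$ on a time strip such that, almost everywhere,
\begin{equation}\label{e.HJ}
|\partial_xh|\le1,\qquad \partial_th=H(\partial_xh),\qquad H(u):=-\tfrac12(1-u^2).
\end{equation}
Then $-\frac12\le\partial_th\le0$, and $u=\partial_xh$ solves Burgers equation $\partial_tu=\frac12\partial_x(u^2)$ weakly. The Bernoulli entropy and its flux are the continuous functions on $[-1,1]$ given by
\[
S(u):=\tfrac{1+u}2\log(1+u)+\tfrac{1-u}2\log(1-u),\qquad J(u):=\int_0^u sS'(s)\,\dd s .
\]
The entropy production of $h$ is the distribution $\mu_h:=\partial_tS(u)-\partial_xJ(u)$. It acts on compactly supported Lipschitz functions. For an open set $U$, let $\mu_h^+(U)$ be the supremum of $\mu_h(\phi)$ over such $\phi$ with support in $U$ and $0\le\phi\le1$. Smooth test functions give the same supremum, and $\mu_h^+$ is superadditive on disjoint open sets. The \textbf{Jensen--Varadhan functional} is
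\[
\JV(h):=\mu_h^+\big((0,T)\times\R\big)\ \text{ if $h$ is a weak solution},\qquad \JV(h):=+\infty\ \text{ for all other }h\in\Dsp .
\]

For $f\in\Lip$, the Hopf--Lax evolution is
\[
\HL_tf(x):=\max_y\{f(y)+p(t,x-y)\},\qquad p(t,x):=-\tfrac t2-\tfrac{x^2}{2t}.
\]
We recall some standard facts \cite{CL83,Daf16}. The maps $\HL_t$ form a semigroup on $\Lip$ and commute with maxima. The maximizers satisfy $|y-x|\le t$, and
\begin{equation}\label{e.HL}
f-\tfrac t2\le\HL_tf\le f,\qquad \HL_tf(x)-\HL_tf'(x)\le\max_{|y-x|\le t}(f-f')(y).
\end{equation}
The function $h(t)=\HL_tf$ is the unique Lipschitz viscosity solution of $\partial_th=H(\partial_xh)$ with $h(0)=f$. Its spatial derivative is the entropy solution of Burgers equation. In particular, $t\mapsto\partial_xh(t)$ is continuous in $L^1_{\mathrm{loc}}$, and $\mu_h\le0$. Here and below, standard statements about smooth entropies pass to $S$ by using $S(\alpha\,\cdot)$ and letting $\alpha\uparrow1$.

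Any weak solution satisfies $\partial_th+v\partial_xh\ge-\frac12(1+v^2)$ for every $v\in\R$. Mollifying and integrating along a line gives
\begin{equation}\label{e.super}
h(t+r,x)\geq h(t,y)+p(r,x-y),\qquad\text{so}\qquad h(t+r)\geq\HL_rh(t).
\end{equation}

\subsection{Boxes, roofs, and approximation}
Set $\lambda:=2\sum_z|z|q(z)$ and $L:=\lambda+3$. The deterministic arguments use only that $L\geq5$. A \textbf{box} of \textbf{size} $r$ is a set
\[
B=B(t,x;r):=(t,t+r)\times(x-2Lr,x+2Lr).
\]
Its \textbf{core} is $[t,t+r]\times[x-Lr,x+Lr]$. Write $B_\star:=B(0,0;1)$. The rescaling of $h$ to $B$, and the \textbf{defect} of $h$ in $B$, are
\[
h^{t,x,r}(s,y):=\frac{h(t+rs,x+ry)-h(t,x)}r,\qquad \dft(h;B):=\frac{|h(t+r,x)-\HL_rh(t)(x)|}r .
\]
The box is \textbf{$\e$-bad} if $\dft(h;B)>\e$. The \textbf{reversal} of $h$ is $\til h(t,x):=-h(T-t,-x)$. Reversal preserves weak solutions and changes the sign of the entropy production.

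\begin{defn}
A Lipschitz $h\in\Dsp$ is \textbf{sparse} if, for all $\e>0$ and $K<\infty$, the sum of the sizes is uniformly bounded over finite families of disjoint $\e$-bad boxes in $[0,T]\times[-K,K]$. It is \textbf{tame} if both $h$ and $\til h$ are sparse.
\end{defn}

We will see that tameness follows either from $\JV(h)<\infty$ or from $h$ having a finite probabilistic cost.

The model of a bad box is a straight antishock. Let $P_a(t,x):=ax+H(a)t$. For $-1\le b\le a\le1$, the \textbf{roof} $A_{a,b}:=\min\{P_a,P_b\}$ is a weak solution. Its \textbf{ridge} is the line $x=vt$, where $v:=-\frac{a+b}2$. Its entropy production is the measure $c(a,b)\,\dd t$ on the ridge, where
\begin{equation}\label{e.c}
c(a,b):=J(a)-J(b)-\tfrac{a+b}2\big(S(a)-S(b)\big)=\frac12\int_b^a\frac{(a-s)(s-b)}{1-s^2}\,\dd s .
\end{equation}
The Hopf--Lax evolution of $A_{a,b}(0)$ equals $p$ on $\{-at\le x\le-bt\}$ and equals $A_{a,b}$ elsewhere. Hence
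\begin{equation}\label{e.roofdefect}
\dft\big(A_{a,b};B(0,x;1)\big)\le\tfrac18(a-b)^2,\ \text{ with equality at $x=v$ and value $0$ for $x\notin(-a,-b)$.}
\end{equation}

Finitely many straight antishocks suffice to approximate any solution of finite cost.

\begin{thmapprox}
If $\JV(h)<\infty$, there are weak solutions $g_j\to h$ in $\Dsp$ such that $g_j(0)=h(0)$, $\JV(g_j)\to\JV(h)$, and each $\mu_{g_j}$ is nonpositive off finitely many line segments.
\end{thmapprox}

\subsection{The main result}
Fix $\mathfrak h_{\mathrm{ic}}\in\Lip$, and take deterministic initial conditions with $\dist(\hh_N(0),\mathfrak h_{\mathrm{ic}})\to0$. Let $\Rate(h):=\JV(h)$ if $h(0)=\mathfrak h_{\mathrm{ic}}$, and $\Rate(h):=+\infty$ otherwise.

\begin{thmmain}
For every kernel satisfying \eqref{e.kernel}, $\hh_N$ satisfies the LDP in $\Dsp$ with speed $N$ and rate function $\Rate$. That is, for measurable $\mathcal A\subset\Dsp$,
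\[
-\inf_{\mathcal A^\circ}\Rate\le\liminf_{N\to\infty}\tfrac1N\log\P[\hh_N\in\mathcal A]\le\limsup_{N\to\infty}\tfrac1N\log\P[\hh_N\in\mathcal A]\le-\inf_{\overline{\mathcal A}}\Rate .
\]
The sublevel sets of $\Rate$ are compact.
\end{thmmain}

The Main Theorem of \cite{QT21} states that the TASEP satisfies the LDP in the same space with the lower semicontinuous rate function $\Rate_\star$ obtained by relaxing $\JV$ along elementary solutions. Rate functions are unique, so we have the following.

\begin{cor}
$\Rate_\star=\Rate$ on all of $\Dsp$.
\end{cor}

The next corollary extends the result of \cite{DZ22}, which is the case of the ASEP with $v=0$. There $c(r,-r)=r-(1-r^2)\artanh r$.

\begin{cor}\label{c.onepoint}
Assume \eqref{e.kernel} and $\hh(0,x)=-|x|$. For $|v|<1$ and $0<r<1-|v|$,
\[
\lim_{N\to\infty}\tfrac1N\log\P\big[\hh_N(1,v)\geq p(1,v)+\tfrac12r^2\big]=-c(-v+r,-v-r).
\]
\end{cor}

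\subsection{Some more notation}\label{s.notation}
All particle systems run for all positive times and use the same clocks; this is the basic coupling. Events $E_N$ are \textbf{negligible} if $\frac1N\log\P[E_N]\to-\infty$, uniformly over the initial conditions of all processes involved. Rounding to the lattice changes scaled heights by $O(1/N)$, and we do not display such errors. In this sense $\hh_N^{t,x,r}$ is an exclusion height function at scale $rN$. By the Markov property, estimates for $B_\star$ therefore transfer to any fixed box.

The \textbf{clocks of a box} $B=B(t,x;r)$ are the rings during $(Nt,Nt+Nr)$ with both sites in $N(x-2Lr,x+2Lr)$. Disjoint boxes have independent clocks. The \textbf{confined process} $\hh_N^{[B]}$ starts from $\hh_N(t)$ at time $t$ and uses only the clocks of $B$.

Homogeneous product measures are invariant, and the time reversal of the stationary process has kernel $q(-\,\cdot)$ \cite[Chapter~VIII]{Lig85}. Let $\Pst$ be the stationary law with density $\frac12$. Reflecting space restores the kernel $q$. Thus, under $\Pst$, the processes $\til\hh_N$ and $\hh_N$ have the same law modulo additive constants.

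\section{Weak solutions: defects and blow-ups}\label{s.blowup}

\subsection{Entropy production and defects}
By \eqref{e.c}, for all $a,b\in[-1,1]$,
\begin{equation}\label{e.Q}
Q(a,b):=(a-b)\big(J(a)-J(b)\big)-\big(H(a)-H(b)\big)\big(S(a)-S(b)\big)\geq\tfrac1{12}(a-b)^4 .
\end{equation}
Indeed, $Q$ is symmetric and equals $(a-b)c(a,b)$ for $a\geq b$.

\begin{lem}\label{l.basic}
Let $g,g_1,g_2,\ldots$ be weak solutions, and let $U$ be open.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item If $g_j\to g$ locally uniformly in $U$, then $\mu_g^+(U)\le\liminf_j\mu_{g_j}^+(U)$.
\item If $\mu_{g_i}\le\nu_i$ in $U$ for nonnegative measures $\nu_1,\nu_2$, then $\max\{g_1,g_2\}$ is a weak solution with entropy production at most $\nu_1+\nu_2$ in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $u_j=\partial_xg_j$ and $u=\partial_xg$.

(a) We have $u_j\rightharpoonup u$ and $u_j^2=1+2\partial_tg_j\rightharpoonup u^2$. So $u_j\to u$ in $L^2_{\mathrm{loc}}$, and $\mu_{g_j}(\phi)\to\mu_g(\phi)$ for each $\phi$.

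(b) The gradients of $g_1$ and $g_2$ agree almost everywhere on $\{g_1=g_2\}$, so the maximum is a weak solution. Let $\chi:\R\to[0,1]$ be smooth and nondecreasing, and evaluate it at $g_1-g_2$. For $\phi\geq0$, the sum $\mu_{g_1}(\phi\chi)+\mu_{g_2}(\phi(1-\chi))$ equals
\[
\iint\Big(-\partial_t\phi\,\big[\chi S(u_1)+(1-\chi)S(u_2)\big]+\partial_x\phi\,\big[\chi J(u_1)+(1-\chi)J(u_2)\big]\Big)+\iint\phi\,\chi'\,Q(u_1,u_2).
\]
The sum is at most $(\nu_1+\nu_2)(\phi)$, and the last integral is nonnegative. Drop that integral and let $\chi\to\mathbf 1_{(0,\infty)}$.
\end{proof}

\begin{lem}\label{l.defect}
For each $\e>0$ there is $\kappa>0$ such that $\mu_h^+(B)\geq\kappa r$ for every weak solution $h$ and every $\e$-bad box $B$ of size $r$.
\end{lem}

\begin{proof}
By scaling, take $B=B_\star$. Suppose that $B_\star$ is $\e$-bad for weak solutions $h_j$ with $h_j(0,0)=0$ and $\mu^+_{h_j}(B_\star)\to0$. Along a subsequence, $h_j\to g$ locally uniformly. By \eqref{e.super}, $g(1,0)>m:=\HL_1g(0)(0)$.

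Put $w(t,x):=-p(1-t,x)+\alpha/(1-t)$, so that $\partial_tw-H(\partial_xw)\geq\alpha$. Choose $t_0$ close to $1$, and then $\alpha>0$ small, so that $(g-w)(t_0,0)>m$. We have $g-w<m$ at $t=0$, and $g-w\to-\infty$ as $t\to1$ or $|x|\to\infty$. Hence $g-w$ has a maximum at a point $\zeta$ with time coordinate in $(0,1)$. There $|\partial_xw|\le1$, so $\zeta\in B_\star$.

For small $\rho>0$, define
\[
\phi_j:=\big(h_j-w-(g-w)(\zeta)+\tfrac12\rho^2-|\cdot-\zeta|^2\big)_+
\]
in the disc of radius $\rho$ about $\zeta$, and set $\phi_j:=0$ elsewhere. For large $j$, this function is Lipschitz, is compactly supported in the disc, and takes values in $[0,1]$. The area of $\Omega_j:=\{\phi_j>0\}$ is bounded below uniformly in $j$.

Regard $u=\partial_xh_j$ as a random variable under the uniform law on $\Omega_j$, with mean $\langle u\rangle$. Since $\iint\nabla\phi_j=0$, we have $(\langle H(u)\rangle,\langle u\rangle)=\nabla w(\zeta)+O(\rho)$. Consequently,
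\[
\tfrac12\Var(u)=\langle H(u)\rangle-H(\langle u\rangle)\geq\alpha-O(\rho),
\qquad
\nabla\phi_j=\big(H(u)-\langle H(u)\rangle,\,u-\langle u\rangle\big)+O(\rho)\ \text{ on }\Omega_j .
\]
The implicit constants depend only on $w$ and $\zeta$. With $u'$ an independent copy of $u$, \eqref{e.Q} gives
\[
\frac{\mu_{h_j}(\phi_j)}{|\Omega_j|}=\Cov(u,J(u))-\Cov(H(u),S(u))+O(\rho)=\tfrac12\E\, Q(u,u')+O(\rho)\geq\tfrac16\Var(u)^2-O(\rho).
\]
For a fixed small $\rho$, this contradicts $\mu_{h_j}^+(B_\star)\to0$.
\end{proof}

\begin{prop}\label{p.tame}
If $\JV(h)<\infty$, then $h$ is tame. Every sparse function is a weak solution.
\end{prop}

\begin{proof}
Let $\JV(h)<\infty$. Lemma~\ref{l.defect} and superadditivity show that $h$ is sparse. Take a test function $0\le\psi\le1$ supported in $(0,T)\times(-K,K)$. There is a product cutoff $\phi(t,x)=\phi_1(t)\phi_2(x)$, supported in $(0,T)\times\R$, with $\psi\le\phi\le1$ and $\|\nabla\phi\|_{L^1}\le C(K,T)$. Then
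\[
-\mu_h(\psi)=\mu_h(\phi-\psi)-\mu_h(\phi)\le\JV(h)+C(K,T).
\]
Thus $\mu^+_{\til h}((0,T)\times(-K,K))<\infty$, and $\til h$ is sparse as well.

Now let $h$ be sparse. At a point $(t,x)$ of differentiability, $\dft(h;B(t,x;r))\to|\partial_th-H(\partial_xh)|$ as $r\to0$. Suppose \eqref{e.HJ} fails on a set of positive area. Then, for some $\e,\alpha>0$ and all small $r$, the points $(t,x)$ of a fixed bounded region for which $B(t,x;r)$ is $\e$-bad have area at least $\alpha$. A maximal disjoint family of these boxes has at least $\alpha/(16Lr^2)$ members. Its total size diverges as $r\to0$, a contradiction.
\end{proof}

\subsection{Blow-ups along a curve}
Fix a Lipschitz curve $\gamma:[0,T]\to\R$ with graph $\Gamma$. Let $m_\e(\rho)$ be the supremum of the total size over finite families of disjoint $\e$-bad boxes whose closures lie in $\{0<\dist(\cdot,\Gamma)<\rho\}$.

\begin{lem}\label{l.collar}
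If $h$ is sparse, then $m_\e(\rho)\to0$ as $\rho\to0$.
\end{lem}

\begin{proof}
Suppose $m_\e(\rho)>\alpha>0$ for all $\rho$. Choose a family of total size greater than $\alpha$. It has positive distance from $\Gamma$, so there is a second such family, closer to $\Gamma$ and disjoint from the first. Repeating this contradicts sparsity.
\end{proof}

\begin{prop}\label{p.blowup}
Let $h$ be tame. For almost every $t$, each locally uniform limit point of $h^{t,\gamma(t),r}$ as $r\to0$ equals $A_{a,b}$ or $\max\{P_a,P_b\}$ for some $-1\le b\le a\le1$.
\end{prop}

\begin{proof}
\textbf{Step 1: no defects off the tangent line.}
Let $E_j$ be the set of $t$ for which there are $\frac1j$-bad boxes, of arbitrarily small size $r$, whose closures avoid $\Gamma$ and lie within distance $jr$ of $(t,\gamma(t))$. The corresponding intervals $[t-jr,t+jr]$ with $jr<\rho$ cover $E_j$. By the Vitali covering lemma, the fivefold enlargements of some disjoint subfamily also cover $E_j$. The boxes of this subfamily are disjoint, so $E_j$ has outer measure at most $10j\,m_{1/j}(\rho)$. By Lemma~\ref{l.collar}, $E_j$ is null.

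Discard these sets, together with the analogous sets for $\til h$ and the reversed curve. Take a remaining $t\in(0,T)$ at which $\gamma$ and $h(\cdot,\gamma(\cdot))$ are differentiable, with derivatives $v$ and $\beta$. Put $e:=(1,v)$, and let $g:\R^2\to\R$ be a limit point. Then $g(se)=\beta s$ for all $s$, and \eqref{e.super} gives
\begin{equation}\label{e.superg}
g(\zeta')-g(\zeta)\geq p(\zeta'-\zeta)\qquad\text{whenever $\zeta'$ is later than $\zeta$.}
\end{equation}
By the choice of $t$, both $g$ and $-g(-\,\cdot)$ have zero defect in every box whose closure avoids the line $\R e$.

\textbf{Step 2: characteristics.}
Call a segment \emph{tight} if its endpoints give equality in \eqref{e.superg}. Since $p$ is homogeneous of degree one, subsegments and collinear concatenations of tight segments are tight.

Fix $\zeta\notin\R e$. By Step~1, there are tight segments $[\zeta^-,\zeta]$ and $[\zeta,\zeta^+]$, with $\zeta^-$ earlier and $\zeta^+$ later than $\zeta$. Near $\zeta$,
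\[
g(\zeta^-)+p(\cdot-\zeta^-)\le g\le g(\zeta^+)-p(\zeta^+-\cdot),
\]
with equality at $\zeta$. So $g$ is differentiable at $\zeta$, and $\nabla g(\zeta)=\nabla p(\zeta-\zeta^-)=\nabla p(\zeta^+-\zeta)$. It follows that $\partial_tg=H(\partial_xg)$ at $\zeta$, and that every tight segment starting or ending at $\zeta$ has velocity $-\partial_xg(\zeta)$. The tight segment through $\zeta$ can therefore be prolonged along a straight line, in both directions, for as long as it avoids $\R e$.

\textbf{Step 3: classification.}
We claim that $\partial_eg(\zeta)=\beta$. Suppose the line from Step~2 is parallel to $e$. Then $g$ is affine along it, and the slope must be $\beta$ because $g$ is Lipschitz. Otherwise, a tight segment joins $\zeta$ to a point $\zeta_0\in\R e$. If $\zeta_0$ is earlier than $\zeta$, then for all $s\in\R$,
\[
g(\zeta+se)\geq g(\zeta_0+se)+p(\zeta-\zeta_0)=g(\zeta)+\beta s .
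\]
If $\zeta_0$ is later, the opposite inequality holds. Differentiability at $\zeta$ gives the claim in both cases.

Thus $H(\partial_xg)+v\,\partial_xg=\beta$ everywhere off $\R e$, and $\partial_xg$ takes at most two values. By Darboux's theorem it is constant on each horizontal half-line on either side of $\R e$. Since $\partial_eg=\beta$, the function $g$ is linear on each side, and so equals some $P_a$ there. Continuity across $\R e$ completes the proof.
\end{proof}

\section{Weak solutions: skeletons and proof of Approximation Theorem}\label{s.skeleton}

Throughout this section $h$ is tame. By Proposition~\ref{p.tame} it is a weak solution. We do \emph{not} assume that $\JV(h)<\infty$.

\subsection{Skeletons}
Take $\e,\theta\in(0,1)$ and an integer $n$. Put $K:=1/\e$, $\delta:=T/n$, and $t_k:=k\delta$.

\begin{defn}
A point $y\in[-K-1,K+1]$ is a \textbf{ridge point of layer $k$} if, for some $a,b$,
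\begin{equation}\label{e.ridge}
|a|,|b|\le1-\theta^2,\qquad a-b\geq\e,\qquad |h^{t_k,y,\delta}-A_{a,b}|\le\theta\ \text{ on }[0,1]\times[-5L,5L].
\end{equation}
A \textbf{skeleton} $\Sigma$ consists of a maximal set $\Sigma_k$ of ridge points at mutual distance at least $\delta$ in each layer $0\le k<n$, together with a choice of $(a,b)$ for each of these points. Set
\[
|\Sigma|:=\delta\sum_k\#\Sigma_k,\qquad \cost(\Sigma):=\delta\sum_k\sum_{y\in\Sigma_k}c(a,b).
\]
A pair $(k,x)$ is \textbf{missed} if $|x|\le K$, the box $B(t_k,x;\delta)$ is $\e$-bad, and $\dist(x,\Sigma_k)>L\delta$. A \textbf{chain} is a sequence $x_0,\ldots,x_{n-1}$ with $|x_{k+1}-x_k|\le3L\delta$.
\end{defn}

\begin{prop}\label{p.skeleton}
For each $\e$ there is $C_*=C_*(h,\e)$ with the following property. For every sufficiently small $\theta$, and then all sufficiently large $n$, every skeleton satisfies:
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
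\item the boxes $B(t_k,y;\delta)$, $y\in\Sigma_k$, are disjoint, and $|\Sigma|\le C_*$;
\item along every chain, at most $\e n$ of the pairs $(k,x_k)$ are missed.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Take $\theta<\e^2/32$. Suppose $y,y'\in\Sigma_k$ and $\delta\le|y-y'|\le(5L-1)\delta$. Consider
\[
2h(t_k,y')-h(t_k,y'+\delta)-h(t_k,y'-\delta).
\]
By \eqref{e.ridge} at $y$, this is at most $4\theta\delta$. By \eqref{e.ridge} at $y'$, it is at least $(\e-2\theta)\delta$. This is impossible, so the points of $\Sigma_k$ are more than $(5L-1)\delta\geq(4L+2)\delta$ apart.

Hence the boxes $B(t_k,y;\delta)$ are disjoint, and so are the shifted boxes $B(t_k,y+v\delta;\delta)$, where $v=-\frac{a+b}2$. By \eqref{e.roofdefect}, each shifted box has defect at least $\e^2/8-2\theta>\e^2/16$. Sparsity now bounds $|\Sigma|$ independently of $\theta$ and of large $n$.

(b) Fix $\theta$, and suppose that the statement fails for a sequence $n\to\infty$. Interpolate the offending chains to $3L$-Lipschitz curves through the points $(t_k,x_k)$. Each curve meets $[-K,K]$, so along a subsequence they converge uniformly to a $3L$-Lipschitz curve $\gamma$.

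First consider the missed pairs with $|x_k-\gamma(t_k)|>6L\delta$. Their boxes are disjoint and $\e$-bad. The closures of these boxes avoid the graph of $\gamma$ and approach it uniformly. By Lemma~\ref{l.collar}, there are $o(n)$ such pairs.

Call the other missed pairs \emph{close}. For $t\in(0,T)$, let $k=k(n)$ satisfy $t_k\le t<t_{k+1}$. We claim that, if Proposition~\ref{p.blowup} applies at $t$, then $(k,x_k)$ is close for only finitely many $n$. By dominated convergence in $t$, the claim implies that there are $o(n)$ close pairs, which is the desired contradiction.

Suppose the claim fails. Pass to a subsequence along which $(k,x_k)$ is close and
\[
h^{t,\gamma(t),\delta}\to g,\qquad (t_k-t)/\delta\to s,\qquad (x_k-\gamma(t))/\delta\to\xi .
\]
Then $\dft(g;B(s,\xi;1))\geq\e$. A maximum of two planes $P_a,P_b$ has no defect, so $g=A_{a,b}$. By \eqref{e.roofdefect}, $(a-b)^2\geq8\e$ and $|\xi-vs|\le1$.

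Put $y:=\gamma(t)+v(t_k-t)$. Translation along the ridge changes a roof only by a constant, so $h^{t_k,y,\delta}\to A_{a,b}$ locally uniformly. Multiplying $(a,b)$ by $1-\theta^2$ changes the roof by at most $(5L+1)\theta^2$ on $[0,1]\times[-5L,5L]$. If $\theta$ is small, it follows that $y$ is a ridge point for large $n$. Maximality of $\Sigma_k$ gives $\dist(y,\Sigma_k)<\delta$. Also $|x_k-y|\le2\delta$ for large $n$. Thus $\dist(x_k,\Sigma_k)\le3\delta$, and $(k,x_k)$ is not missed after all.
\end{proof}

Let $\omega(\theta)$ be the supremum of $c(a,b)-\mu_g^+(B_\star)$ over all roofs $A_{a,b}$ and all weak solutions $g$ with $|g-A_{a,b}|\le\theta$ on $B_\star$. Lemma~\ref{l.basic}(a), the continuity of $c$, and compactness in $(a,b)$ show that $\omega(\theta)\to0$ as $\theta\to0$. The constant $C_*$ does not depend on $\theta$. So for each $\e$ we can fix a skeleton $\Sigma=\Sigma^\e$ that satisfies Proposition~\ref{p.skeleton}(a)--(b) and
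\begin{equation}\label{e.parameters}
2\theta\le\e,\qquad\delta\le\e,\qquad|\Sigma^\e|\,\big(\omega(\theta)+10\,\theta\,S'(1-\theta^2)\big)\le\e .
\end{equation}

\subsection{Tracking}
The next lemma will be applied both to a deterministic approximation and to the particle system.

\begin{lem}\label{l.track}
Let $f_0,\ldots,f_n\in\Lip$ and $D_k:=(h(t_k)-f_k)_+$. Suppose that for all $k<n$ and $|x|\le K$,
\begin{align}
f_{k+1}(x)&\geq\HL_\delta f_k(x)-\e\delta,\label{e.T1}\\
D_{k+1}(x)&\le\max_{|x'-x|\le3L\delta}D_k(x')+2\e\delta\qquad\text{if }\dist(x,\Sigma_k)\le L\delta.\label{e.T2}
\end{align}
Then $D_k(x)\le\max_{[-K,K]}D_0+3\e T$ for all $k\le n$ and $|x|\le K-3LT$.
\end{lem}

\begin{proof}
By \eqref{e.T1} and \eqref{e.HL},
\[
D_{k+1}(x)\le\max_{|x'-x|\le\delta}D_k(x')+\e\delta+\delta\dft(h;B(t_k,x;\delta)).
\]
The defect is at most $\frac12$, by \eqref{e.HL}, \eqref{e.super}, and $\partial_th\le0$. Hence the inequality in \eqref{e.T2} holds whenever $(k,x)$ is not missed, and it holds with an extra $\delta/2$ when $(k,x)$ is missed. Iterate backward in $k$, choosing a maximizer at each step. The chosen points stay in $[-K,K]$ and form part of a chain. By Proposition~\ref{p.skeleton}(b), the errors total at most $2\e T+\e n\delta/2\le 3\e T$.
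\end{proof}

\subsection{The cost of a skeleton}

\begin{prop}\label{p.cost}
For every tame $h$, $\ \lim_{\e\to0}\cost(\Sigma^\e)=\JV(h)$ in $[0,\infty]$.
\end{prop}

\begin{proof}
The boxes of the skeleton are disjoint, so the definition of $\omega$ and \eqref{e.parameters} give
\begin{equation}\label{e.costupper}
\cost(\Sigma^\e)\le\JV(h)+\e .
\end{equation}
For the converse we construct weak solutions $g=g^\e$ with $\JV(g)\le\cost(\Sigma^\e)$ and $g^\e\to h$. Lemma~\ref{l.basic}(a) then completes the proof.

\textbf{Step 1: construction.}
Define $W_{a,b}(t,x):=A_{a,b}(t,x)$ if $-at\le x\le-bt$, and $W_{a,b}(t,x):=\HL_t(-|\cdot|)(x)$ otherwise. This is a weak solution with initial condition $-|x|$. For $t>0$, its spatial derivative is locally Lipschitz off the ridge, so its entropy production is $c(a,b)\,\dd t$ on the ridge.

Set $g(0):=h(0)$ and, for $0<s\le\delta$,
\begin{equation}\label{e.g}
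g(t_k+s,x):=\max\Big\{\HL_sg(t_k)(x),\ \max_{y\in\Sigma_k}\big(g(t_k,y)+W_{a,b}(s,x-y)\big)\Big\}.
\end{equation}
Since $g(t_k,y)-|\cdot-y|\le g(t_k)$, the term indexed by $y$ can exceed the Hopf--Lax term only where $-as\le x-y\le-bs$. In particular, $g$ is continuous at the times $t_k$, and it is a weak solution.

\textbf{Step 2: entropy production.}
Let $\nu$ be the sum of the measures $c(a,b)\,\dd t$ on the ridge segments in \eqref{e.g}. Its mass is $\cost(\Sigma^\e)$. By Lemma~\ref{l.basic}(b), $\mu_g\le\nu$ in each open strip $(t_k,t_{k+1})\times\R$. We check that the inequality persists across the times $t_k$.

Put $u:=\partial_xg$, take a test function $\phi\geq0$, and let $\Phi(t):=\int\phi(t,x)S(u(t,x))\,\dd x$. The function $g(t_k+s)$ differs from $\HL_sg(t_k)$ on a set of length $O(s)$. Hence $u(t_k+s)\to u(t_k)$ in $L^1_{\mathrm{loc}}$, and $\Phi(t_k+s)\to\Phi(t_k)$, as $s\downarrow0$. Weak continuity of $u$ and convexity of $S$ give $\liminf_{t\uparrow t_{k+1}}\Phi(t)\geq\Phi(t_{k+1})$. Now multiply $\phi$ by time cutoffs that increase to the indicator of $(t_k,t_{k+1})$. In the limit,
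\[
\int_{t_k}^{t_{k+1}}\!\!\int\big(-\partial_t\phi\,S(u)+\partial_x\phi\,J(u)\big)+\Phi(t_{k+1})-\Phi(t_k)\le\int_{(t_k,t_{k+1})\times\R}\phi\,\dd\nu .
\]
Summing over $k$ gives $\mu_g\le\nu$, so $\JV(g)\le\cost(\Sigma^\e)$.

\textbf{Step 3: convergence.}
We have $\HL_sh(t_k)\le h(t_k+s)$. Where $-as\le x-y\le-bs$, \eqref{e.ridge} gives
\[
\big|h(t_k,y)+W_{a,b}(s,x-y)-h(t_k+s,x)\big|\le\theta\delta .
\]
Induction on $k$ yields $g\le h+\theta T$.

For the other direction, apply Lemma~\ref{l.track} with $f_k=g(t_k)$. Condition \eqref{e.T1} is immediate. For \eqref{e.T2}, take $y\in\Sigma_k$ and $|x-y|\le L\delta$. If $-a\delta\le x-y\le-b\delta$, the last display gives $D_{k+1}(x)\le D_k(y)+\theta\delta$. Otherwise, \eqref{e.roofdefect} and \eqref{e.ridge} give $h(t_{k+1},x)\le\HL_\delta h(t_k)(x)+2\theta\delta$, and \eqref{e.T2} follows from \eqref{e.HL}.

Therefore $g(t_k)\geq h(t_k)-3\e T$ for $|x|\le K-3LT$. Both functions are $\frac12$-Lipschitz in time, so $g^\e\to h$.
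\end{proof}

\begin{proof}[Proof of Approximation Theorem]
By Proposition~\ref{p.tame}, $h$ is tame. Take the solutions $g^\e$ just constructed. Their entropy production is nonpositive off the ridge segments. Step~2, \eqref{e.costupper}, and Lemma~\ref{l.basic}(a) give $\JV(g^\e)\to\JV(h)$.
\end{proof}

\section{Microscopic analysis: stability}\label{s.stability}

For two coupled configurations, a \textbf{discrepancy} is a site where $\eta\neq\eta'$, and its sign is that of $\eta-\eta'$. A ring used by both processes either leaves the discrepancies unchanged, moves one of them between the two sites involved, or annihilates two of opposite signs.

\subsection{Localization}

\begin{lem}\label{l.local}
For every box $B$ and $\e>0$, the event that $|\hh_N-\hh_N^{[B]}|>\e$ somewhere in the core of $B$ is negligible.
\end{lem}

\begin{proof}
Take $B=B_\star$. To \emph{cut} at $j$ means to delete the clocks that span $j$. Inside $B_\star$, the confined process is obtained by cutting at the two sides of the box. We make the cuts one at a time. So let $\hh$ use a fixed subset of the clocks, let $\hh'$ use the same subset cut at $0$, and let $\hh(0)=\hh'(0)$. Since $L>\lambda+2$, it suffices to bound $|\hh-\hh'|(t,x)$ for $t\le N$ and $|x|\geq(\lambda+2)N+2$.

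Take a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
\[
Y_t:=\sum_{\text{discrepancies }x}\chi\Big(\frac{|x|-\lambda t}N\Big).
\]
There are finitely many discrepancies, and $\hh-\hh'$ vanishes far away on both sides. Hence $|\hh-\hh'|\le2Y_t$ in the region of interest.

Fix $M>0$. We bound the drift of $e^{MY_t}$, divided by $e^{MY_t}$, for $t\le N$. A ring of a deleted clock increases $Y$ by at most $2$, and only if its length exceeds $N$. These rings contribute at most $e^{2M}\sum_{|z|>N}|z|q(z)=o(1)$.

Through the common clocks, a discrepancy at $x$ moves to $x+z$ at rate at most $\bar q(z):=q(z)+q(-z)$. With $s=(|x|-\lambda t)/N$, its contribution is at most
\[
\sum_z\bar q(z)\Big(e^{M[\chi(s+|z|/N)-\chi(s)]}-1\Big)-\frac{M\lambda}N\chi'(s)\le C(M)\sum_z\bar q(z)\min\Big\{\frac{|z|}N,\frac{z^2}{N^2}\Big\}=o\Big(\frac1N\Big).
\]
Here the linear terms cancel because $\sum_z|z|\bar q(z)=\lambda$, and the last step is dominated convergence. The contribution is nonpositive when $s\geq2$, so only $O(N)$ discrepancies matter.

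Thus $e^{MY_t-\alpha_Nt}$ is a supermartingale on $[0,N]$ for some deterministic $\alpha_N\to0$. The maximal inequality gives $\P[\sup_{t\le N}Y_t>\e N]\le e^{-M\e N+o(N)}$, and $M$ is arbitrary.
\end{proof}

The confined height function does not move at the sides of its box. In a box of size $\delta$, it therefore moves by at most $4L\delta$ anywhere. Covering $[-K,K]$ by cores shows that, for fixed $t,\delta,K$,
\begin{equation}\label{e.time}
\big\{|\hh_N(t+s,x)-\hh_N(t,x)|>5L\delta\ \text{ for some }0\le s\le\delta,\ |x|\le K\big\}\quad\text{is negligible.}
\end{equation}
Let $\calK_M$ be the compact set of $h\in\Dsp$ that are $5L$-Lipschitz in time and satisfy $|h(0,0)|\le M$. Apply \eqref{e.time} on a fine time grid, interpolate $\hh_N$ linearly in time, and extend it constantly in $x$ outside $[-K,K]$. This shows that, for every $\e>0$,
\begin{equation}\label{e.tight}
\big\{|\hh_N(0,0)|\le M,\ \dist_T(\hh_N,\calK_M)>\e\big\}\quad\text{is negligible.}
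\end{equation}

\subsection{Comparison of heights}
For nearest-neighbor kernels, the basic coupling preserves the order of height functions. For other kernels it does not, because opposite discrepancies can jump over each other. We show that a macroscopic violation of order needs about $N^2$ such crossings, which annihilation prevents.

\begin{prop}\label{p.stable}
Let $\hh_N,\hh_N'$ be coupled processes and let $\e>0$. Off a negligible event,
\[
\max_{|x|\le L}(\hh_N-\hh_N')(1,x)\le\max_{|x|\le2L}(\hh_N-\hh_N')(0,x)+\e .
\]
The same holds if one or both processes are confined to $B_\star$.
\end{prop}

\begin{proof}
By Lemma~\ref{l.local}, we may confine both processes. Let $\Lambda$ be the set of sites of $B_\star$, so that $|\Lambda|\le5LN$. Only sites and clocks in $\Lambda$ are considered below.

\textbf{Step 1: a quadratic potential.}
Let $D_t$ be $\frac12(\hh-\hh')(t)$ minus its initial maximum over the box. With $F(d):=(d_+)^2$, put
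\[
V_t:=\sum_{x\in\Lambda}\big|F(D_t(x+1))-F(D_t(x))\big| .
\]
Then $V_0=0$. Since $D_t\le0$ at the sides of the box, $V_t\geq F(\max D_t)$.

Consider a ring with endpoints $x_-<x_+$ and length $l=x_+-x_-$. It shifts $D$ on $(x_-,x_+]$ by one common amount in $\{0,\pm1\}$, so it affects only the terms with $x\in[x_-,x_+]$. Call the ring \emph{mixed} if, just before it, $[x_-,x_+]$ contains discrepancies of both signs.

If the ring is not mixed, $D$ is monotone on $[x_-,x_++1]$ both before and after, with the same end values. So $V$ does not change. If the ring is mixed, each term with $x_-<x<x_+$ changes by at most $2$. Both before and after the ring, the term at $x_\pm$ is within $2(l+1)$ of $F'(D(x_-))\mathbf 1\{x_\pm\text{ is a discrepancy}\}$. The number of discrepancies at these two sites does not increase. Hence $V$ increases by at most $2l+8(l+1)\le18l$.

It therefore suffices to show, for each $\e>0$, that the mixed rings during $[0,N]$ have total length at most $2\e N^2$ off a negligible event.

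\textbf{Step 2: long rings.}
Fix $M>0$. Let $\Xi$ be the total length of all rings of length greater than $R$. Then
\[
\log\E\, e^{M\Xi/N}\le N|\Lambda|\sum_{R<|z|\le|\Lambda|}q(z)\big(e^{M|z|/N}-1\big)\le C(M)\,N\sum_{|z|>R}|z|q(z).
\]
Choose $R$ so that the right side is at most $N$. Then $\P[\Xi>\e N^2]\le e^{(1-M\e)N}$.

Let $\mathcal N_t$ count the mixed rings of length at most $R$ up to time $t$. Since $M$ is arbitrary, it remains to prove that $\{\mathcal N_N>\e'N^2\}$ is negligible for all fixed $R$ and $\e'>0$.

\textbf{Step 3: annihilation is usually possible.}
Call a site $x$ \emph{mixed} if $[x,x+R]$ contains discrepancies of both signs. The process $\mathcal N$ increases at a rate of at most $\lambda$ times the number of mixed sites.

By \eqref{e.kernel}, there is $R_1$ such that every integer $\geq R_1$ is a sum of elements of the support of $q$. Fix a large integer $\ell$. Call a mixed site $x$ \emph{lonely} if $[x+R+R_1,x+\ell]$ contains no discrepancy. In that case $[x+R+R_1,x+\ell-R]$ contains no mixed site. So the number of lonely sites is at most
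\begin{equation}\label{e.lonely}
(R+R_1)\big(1+|\Lambda|/(\ell-R)\big).
\end{equation}

If $x$ is mixed and not lonely, there are opposite discrepancies $y<y'$ in $[x,x+\ell]$ with $y'-y\geq R_1$. They are joined by a self-avoiding path from $y$ to $y'$ with steps in the support of $q$. The path can be chosen in $U_x:=[x-\ell',x+\ell']$, where $\ell'$ depends only on $\ell$ and $q$. Suppose $U_x\subset\Lambda$. A sequence of at most $m_0=m_0(\ell')$ rings along the path pushes the particles on it, in both configurations, to its far end. The two configurations are then ordered on the path, so an annihilation has occurred.

\textbf{Step 4: counting mixed rings.}
For $x$ with $U_x\subset\Lambda$, let $m_x\in[1,\infty]$ be the least number of rings of positive-rate clocks inside $U_x$ that produces an annihilation. By Step~3, $m_x\le m_0$ if $x$ is mixed and not lonely.

Let $q_*$ be the least positive rate of a clock inside $U_x$. The clocks touching $U_x$ have total rate at most $q^*:=\lambda(2\ell'+1)$. Put
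\[
\beta:=(q^*+1)/q_*,\qquad \psi_x:=\beta^{m_0-m_x}\mathbf 1\{m_x\le m_0\}.
\]
Let $\mathcal L$ be the generator of the coupled process. If $2\le m_x\le m_0$, some clock lowers $m_x$ by one, so $\mathcal L\psi_x\geq(q_*\beta-q^*)\psi_x\geq1$. If $m_x>m_0$, then $\mathcal L\psi_x\geq0$. If $m_x=1$, then $\mathcal L\psi_x\geq-q^*\beta^{m_0}$. Annihilations occur at a rate of at least $q_*(2\ell'+1)^{-1}\#\{x:m_x=1\}$. Thus, for a large constant $C$ independent of $N$,
\[
\Psi:=C\,\#\{\text{discrepancies}\}-\sum_x\psi_x\qquad\text{satisfies}\qquad\mathcal L\Psi\le-\#\{x:m_x\le m_0\}.
\]

The drift of $Z:=\mathcal N+\lambda\Psi$ is therefore at most $\lambda(\#\{\text{lonely sites}\}+2\ell')$. By \eqref{e.lonely}, this is at most $\e'N/2$ if we take first $\ell$ and then $N$ large. The jumps of $Z$ are bounded independently of $N$ and occur at total rate $O(N)$. For $0<\kappa\le1$, it follows that
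\[
\E\, e^{\kappa(Z_N-Z_0)}\le\exp\big(\tfrac12\kappa\e'N^2+C'\kappa^2N^2\big).
\]
Since $|\Psi|=O(N)$, choosing $\kappa$ small gives $\P[\mathcal N_N>\e'N^2]\le e^{-\kappa\e'N^2/4}$ for large $N$.
\end{proof}

\section{Microscopic analysis: the cost of a box}\label{s.box}

\subsection{A general bad box}
We use the following form of the hydrodynamic limit, proved in Appendix~\ref{s.hydro}.

\begin{lem}\label{l.hydro}
For every $K$, $\ \max_{|x|\le K}|\hh_N(1,x)-\HL_1\hh_N(0)(x)|\to0$ in probability, uniformly over initial conditions.
\end{lem}

The convergence is automatically exponentially fast.

\begin{prop}\label{p.exp}
For each $\e>0$ there is $\kappa>0$ such that $\P[\dft(\hh_N;B_\star)>\e]\le e^{-\kappa N}$ for all large $N$ and all initial conditions.
\end{prop}

\begin{proof}
For $\ell\geq1$, put
\[
Y_{k,j}:=\frac1\ell\max_{x\in[j\ell,(j+1)\ell]}\big|\hh((k+1)\ell,x)-\HL_\ell\hh(k\ell)(x)\big| .
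\]
Condition on the process up to time $k\ell$. By Lemma~\ref{l.hydro}, $Y_{k,j}\to0$ in probability as $\ell\to\infty$, uniformly in the conditioning. Also $Y_{k,j}\le3+2\Pi/\ell$, where $\Pi$ counts the rings that span one fixed integer of the interval and is Poisson with mean $\lambda\ell/2$. By uniform integrability, there is $\ell_0$ such that the conditional expectation of $e^{3Y_{k,j}/\e}$ is at most $2$ for all $\ell\geq\ell_0$.

Write $N=n\ell$ with $n$ an integer and $\ell\in[\ell_0,2\ell_0]$. The semigroup property and \eqref{e.HL} give
\[
\dft(\hh_N;B_\star)\le\frac1n\max\sum_{k<n}Y_{k,j_k},
\]
where the maximum is over the at most $3^n$ sequences with $j_{n-1}=0$ and $|j_{k+1}-j_k|\le1$. The probability in question is therefore at most $3^n2^ne^{-3n}\le e^{-n}\le e^{-N/(2\ell_0)}$.
\end{proof}

\subsection{A roof}
Fix $-1<b<a<1$, and write $A=A_{a,b}$, $v=-\frac{a+b}2$, and $c=c(a,b)$. The \textbf{roof process} $\XX_N$ starts from a lattice approximation of $A(0)$ and is confined to $B_\star$. It is a function of the clocks of $B_\star$ alone. By rescaling, every box has its own roof process.

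\begin{prop}\label{p.roof}
For every $\rho>0$,
\begin{align}
\liminf_{N\to\infty}\tfrac1N\log\P\big[\XX_N(1)\geq A(1)-\rho\text{ on }[-L,L]\big]&\geq-c,\label{e.rooflow}\\
\limsup_{N\to\infty}\tfrac1N\log\P\big[\XX_N(1,v)\geq A(1,v)-\rho\big]&\le-c+\big(S'(a)-S'(b)\big)\rho.\label{e.roofup}
\end{align}
\end{prop}

\begin{proof}
In this proof $T=1$, and $C$ may depend on $a$ and $b$.

\textbf{Step 1: a roof with flat ends.}
Let $u_0$ equal $a$ on $[-5L,0)$, equal $b$ on $(0,5L]$, vanish for $|x|\geq5L+2$, and be affine on the two remaining intervals. It is $\frac12$-Lipschitz on each half-line, so its characteristics do not cross up to time $1$. Define $u(t,y-tu_0(y)):=u_0(y)$ for $y\neq0$, and $u:=\partial_xA$ in the remaining region $-at\le x\le-bt$.

Let $G$ be the weak solution with $\partial_xG=u$ and $G(0,0)=0$. Then $G=A$ for $|x|\le4L$, and $G(1)=\HL_1G(0)$ for $|x|\geq1$. The function $u$ is compactly supported and is Lipschitz on each side of the ridge. Hence
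\begin{equation}\label{e.balance}
\int S(u(1,x))\,\dd x-\int S(u(0,x))\,\dd x=c .
\end{equation}
The only jump of $\partial_x\til G$ goes upward, from $b$ to $a$, and is thus entropic. So $\til G(1)=\HL_1\til G(0)$.

\textbf{Step 2: two changes of measure.}
Work under $\Pst$, with $\hh(0,0)=0$. For $i=0,1$, set
\[
R_i:=\prod_{x\in\Z}\big(1+\eta(iN,x)\,u(i,x/N)\big),\qquad \dd\Pst_i:=R_i\,\dd\Pst .
\]
These are probability measures. Under $\Pst_0$, the process starts from the product measure with profile $u(0)$, and the clocks have their usual law. Under $\Pst_1$, by Section~\ref{s.notation}, the reversed process is an exclusion process with kernel $q$, started from the product measure with profile $\partial_x\til G(0)$.

For $\eta=\pm1$ we have $\log(1+\eta u)=S(u)+S'(u)(\eta-u)$. Let $\sigma_i$ be the finite signed measure $\partial_x[S'(u(i,\cdot))]$. Summation by parts and \eqref{e.balance} give, uniformly over paths,
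\begin{equation}\label{e.ratio}
\frac1N\log\frac{R_1}{R_0}=c-\int(\hh_N-G)(1,\cdot)\,\dd\sigma_1+\int(\hh_N-G)(0,\cdot)\,\dd\sigma_0+o(1).
\end{equation}
The measure $\sigma_i$ has an atom of mass $S'(b)-S'(a)<0$ at $iv$. The rest of it is supported in $\{4L\le|x|\le6L\}$.

\textbf{Step 3: the lower bound.}
Let $E$ be the event that $|\hh_N(i)-G(i)|\le\e$ on $[-7L,7L]$ for $i=0,1$. The law of large numbers and Lemma~\ref{l.hydro}, applied to the reversed process, give $\Pst_1[E]\to1$. The additive constant is fixed here by $\hh_N(0,0)=G(0,0)$. By \eqref{e.ratio},
\[
\Pst_0[E]=\int_E\frac{R_0}{R_1}\,\dd\Pst_1\geq e^{-N(c+C\e+o(1))}.
\]
On $E$, off a negligible event, Proposition~\ref{p.stable} gives $\XX_N(1)\geq A(1)-3\e$ on $[-L,L]$. Letting $\e\to0$ proves \eqref{e.rooflow}.

\textbf{Step 4: the upper bound.}
Let $E'$ be the event in \eqref{e.roofup}. Let $E''$ be the event that $|\hh_N(0)-G(0)|\le\e$ on $[-7L,7L]$, and that the two processes confined to $B(0,\pm5L;1)$ are within $\e$ of $G(1)$ at time $1$ in their cores. Under $\Pst_0$, the events $E'$ and $E''$ are independent. Lemmas~\ref{l.local} and \ref{l.hydro} give $\Pst_0[E'']\to1$.

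On $E'\cap E''$, off a negligible event, Proposition~\ref{p.stable} and Lemma~\ref{l.local} give
\[
\hh_N(1,v)\geq G(1,v)-\rho-2\e,\qquad |\hh_N(1)-G(1)|\le2\e\ \text{ on }\{4L\le|x|\le6L\}.
\]
There \eqref{e.ratio} is at least $c-(S'(a)-S'(b))\rho-C\e-o(1)$. Since $\int(R_1/R_0)\,\dd\Pst_0=1$, Markov's inequality proves \eqref{e.roofup} upon letting $\e\to0$.
\end{proof}

\section{Hydrodynamic large deviations: proof of Main Theorem}\label{s.main}

\subsection{The upper bound}
For $h\in\Dsp$, define
\[
\Rlow(h):=-\lim_{\rho\to0}\limsup_{N\to\infty}\frac1N\log\sup\P\big[\dist_T(\hh_N,h)<\rho\big],
\]
where the supremum is over initial conditions. This function is lower semicontinuous by construction.

\begin{prop}\label{p.upper}
$\Rlow\geq\JV$ on $\Dsp$.
\end{prop}

\begin{proof}
Assume $\Rlow(h)<\infty$. By \eqref{e.tight}, $h$ is Lipschitz.

\textbf{Step 1: $h$ is sparse.}
Fix $\e$ and $K$. Let $E_\rho$ be the event that $\hh_N-h$ has oscillation at most $\rho$ on $[0,T]\times[-K,K]$. Take disjoint $\e$-bad boxes $B_1,\ldots,B_m$ in this region, of sizes $r_i$, listed by increasing starting time. Put $F_i:=\{\dft(\hh_N^{[B_i]};B_i)>\e\}$. For small $\rho$, Lemma~\ref{l.local} shows that $E_\rho\subset\bigcap_iF_i$ up to a negligible event.

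By Proposition~\ref{p.exp} and Lemma~\ref{l.local}, for large $N$ the event $F_i$ has probability at most $2e^{-\kappa r_iN}$, whatever the heights at the bottom of $B_i$. Here $\kappa>0$ depends only on $\e$ and $q$. These heights, and the events $F_1,\ldots,F_{i-1}$, do not depend on the clocks of $B_i$. So the bounds multiply:
\begin{equation}\label{e.product}
\sup\P[E_\rho]\le\exp\Big(-\kappa N\sum_ir_i+o(N)\Big).
\end{equation}
Thus $\kappa\sum_ir_i\le\Rlow(h)$.

\textbf{Step 2: $\til h$ is sparse.}
Now let the boxes be $\e$-bad for $\til h$. Under $\Pst$, the reversal $\til\hh_N$ is an exclusion height function. The proof of \eqref{e.product} therefore gives $\Pst[E_\rho]\le\exp(-\kappa N\sum_ir_i+o(N))$ for small $\rho$.

With $r:=T+K$, the core of $B(0,0;r)$ contains $[0,T]\times[-K,K]$. Any given initial configuration on the sites of this box has $\Pst$-probability at least $2^{-4LrN-1}$. By Lemma~\ref{l.local}, up to a superexponentially small error,
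\[
\sup\P[E_{\rho/2}]\le2^{4LrN+1}\,\Pst[E_\rho].
\]
Hence $\kappa\sum_ir_i\le\Rlow(h)+4Lr\log2$. This proves that $h$ is tame.

\textbf{Step 3: the sharp constant.}
Take the skeleton $\Sigma^\e$ of $h$. Suppose $\hh_N$ is close enough to $h$. Then, in each box of the skeleton, the rescaled $\hh_N$ is within $2\theta$ of the corresponding roof $A$. By Proposition~\ref{p.stable}, off a negligible event, the roof process of each such box satisfies $\XX_{\delta N}(1,v)\geq A(1,v)-5\theta$.

The boxes are disjoint, so these events are independent. By \eqref{e.roofup} and \eqref{e.parameters},
\[
\Rlow(h)\geq\cost(\Sigma^\e)-10\,\theta\,S'(1-\theta^2)\,|\Sigma^\e|\geq\cost(\Sigma^\e)-\e .
\]
Let $\e\to0$ and use Proposition~\ref{p.cost}.
\end{proof}

Let $\mathcal C\subset\Dsp$ be closed. Cover the compact set $\mathcal C\cap\calK_M$ by finitely many small open balls, to which Proposition~\ref{p.upper} applies. The rest of $\mathcal C$ has positive distance from $\calK_M$, so \eqref{e.tight} applies to it. We obtain
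\begin{equation}\label{e.closed}
\limsup_{N\to\infty}\frac1N\log\sup_{|\hh_N(0,0)|\le M}\P[\hh_N\in\mathcal C]\le-\inf_{\mathcal C}\JV .
\end{equation}
If $\hh_N(0)\to\mathfrak h_{\mathrm{ic}}$, then a small ball about any $h$ with $h(0)\neq\mathfrak h_{\mathrm{ic}}$ has probability zero for large $N$. The same covering then gives the upper bound in Main Theorem.

We also note that, for fixed $\delta,\alpha,K>0$,
\begin{equation}\label{e.lowertail}
\big\{\hh_N(\delta,x)\le\HL_\delta\hh_N(0)(x)-\alpha\ \text{ for some }|x|\le K\big\}\quad\text{is negligible.}
\end{equation}
Indeed, this set of paths is closed and invariant under adding constants. By \eqref{e.super} it contains no weak solution, so \eqref{e.closed} applies with right side $-\infty$.

\subsection{The lower bound}
Let $\Rate(h)<\infty$. By Proposition~\ref{p.tame}, $h$ is tame. Take its skeleton $\Sigma^\e$, and write $f_k:=\hh_N(t_k)$. We will force antishocks in the boxes of the skeleton, but only where the process is not already too high.

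Call $y\in\Sigma_k$ \textbf{active} if $f_k(y)\le h(t_k,y)+7L\delta$. Let $E_{k,y}$ be the event that the roof process of $B(t_k,y;\delta)$ satisfies the inequality in \eqref{e.rooflow} with $\rho=\e/2$. Condition on the process up to time $t_k$, and let $E_k$ be the intersection of the $E_{k,y}$ over active $y$. By independence and \eqref{e.rooflow}, its conditional probability is at least
\begin{equation}\label{e.layer}
\exp\Big(-N\delta\sum_{y\in\Sigma_k}c(a,b)-o(N)\Big).
\end{equation}

Condition further on $E_k$. We claim that, with probability tending to one uniformly in the past, the following hold for all $|x|\le K$.
\begin{enumerate}[label=(\roman*),leftmargin=26pt]
\item $|\hh_N(t,x)-f_k(x)|\le5L\delta$ for $t\in[t_k,t_{k+1}]$.
\item $f_{k+1}(x)\geq\HL_\delta f_k(x)-\e\delta$.
\item If $y$ is active and $|x-y|\le L\delta$, then
\[
f_{k+1}(x)\geq A_{a,b}(\delta,x-y)+\min_{|x'-y|\le2L\delta}\big(f_k(x')-A_{a,b}(0,x'-y)\big)-\e\delta .
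\]
\item If $|x-y|>5L\delta$ for every active $y$, then $f_{k+1}(x)\le\HL_\delta f_k(x)+\e\delta$.
\end{enumerate}
By \eqref{e.layer}, negligible events remain negligible under this conditioning. So (i), (ii), and (iii) follow from \eqref{e.time}, \eqref{e.lowertail}, and Proposition~\ref{p.stable}, respectively. The points in (iv) are covered by the cores of finitely many boxes $B(t_k,x';\delta)$, $x'\in\delta\Z$, that are disjoint from the active boxes. The conditioning does not affect the processes confined to these boxes. So (iv) follows from Lemmas~\ref{l.local} and \ref{l.hydro}.

By the Markov property and \eqref{e.costupper}, (i)--(iv) hold in all layers with probability at least
\begin{equation}\label{e.alllayers}
\exp\big(-N(\JV(h)+\e)-o(N)\big).
\end{equation}
We show that $\hh_N$ is close to $h$ on this event.

To bound $\hh_N$ from below, we use Lemma~\ref{l.track}. Condition \eqref{e.T1} is (ii). For \eqref{e.T2}, take $y\in\Sigma_k$ and $|x-y|\le L\delta$. If $y$ is active, (iii) and \eqref{e.ridge} give
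\[
f_{k+1}(x)\geq h(t_{k+1},x)-\max_{|x'-y|\le2L\delta}D_k(x')-(\e+2\theta)\delta ,
\]
which implies \eqref{e.T2}. If $y$ is not active, (i) gives
\[
f_{k+1}(x)\geq f_k(y)-6L\delta>h(t_k,y)+L\delta\geq h(t_{k+1},x),
\]
so $D_{k+1}(x)=0$. Thus $f_k\geq h(t_k)-3\e T-o(1)$ for $|x|\le K-3LT$.

To bound $\hh_N$ from above, put $O_k:=f_k-h(t_k)$. If $x$ is within $5L\delta$ of an active point, (i) and the Lipschitz bounds give $O_{k+1}(x)\le23L\delta$. Otherwise, (iv), \eqref{e.HL}, and \eqref{e.super} give $O_{k+1}(x)\le\max_{|x'-x|\le\delta}O_k(x')+\e\delta$. By induction, $O_k\le23L\delta+\e T+o(1)$ for $|x|\le K-T$.

Property (i) extends these bounds to all times, with an additional error of order $L\delta$. Recall that $\delta\le\e$ and $K=1/\e$. Given $\rho>0$, our event is therefore contained in $\{\dist_T(\hh_N,h)<\rho\}$ once $\e$ is small and $N$ is large. Letting $\e\to0$ in \eqref{e.alllayers} gives
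\[
\liminf_{N\to\infty}\tfrac1N\log\P[\dist_T(\hh_N,h)<\rho]\geq-\Rate(h),
\]
which is the lower bound.

This bound and Proposition~\ref{p.upper} show that $\Rate=\Rlow$ on the closed set $\{h(0)=\mathfrak h_{\mathrm{ic}}\}$. Hence $\Rate$ is lower semicontinuous. It is infinite off some $\calK_M$, so its sublevel sets are compact. The proof of Main Theorem is complete. \qed

\begin{proof}[Proof of Corollary~\ref{c.onepoint}]
Put $a=-v+r$ and $b=-v-r$, so that $A_{a,b}(1,v)=p(1,v)+\frac12r^2$. Since $-|x|\le A_{a,b}(0,x)$, Proposition~\ref{p.stable} and \eqref{e.roofup} give the upper bound. For the lower bound, apply Main Theorem with $T=1$ to a small ball about $W_{-v+r',-v-r'}$, and let $r'\downarrow r$.
\end{proof}

\appendix

\section{The hydrodynamic limit}\label{s.hydro}

Versions of Lemma~\ref{l.hydro} are well known \cite{Rez91,BGRS10,MRS10}. To cover exactly the assumptions \eqref{e.kernel}, we derive it from Section~\ref{s.stability}, using the standard argument for monotone schemes \cite{BS91}.

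\begin{proof}[Proof of Lemma~\ref{l.hydro}]
First start from the product measure with mean $a\in[-1,1]$. The increments $\hh(1,x)-\hh(0,x)$, $x\in\Z$, form a stationary ergodic sequence, since they are a factor of the initial configuration and the clocks. They are integrable, with mean $-2\cdot\frac{1-a^2}4\sum_zzq(z)=H(a)$. For $\rho>0$, their average over $|x|\le\rho N$ tends to $H(a)$ in $L^1$. By stationarity in time, so does the average of $\hh_N(1,x)-\hh_N(0,x)$ over $|x|\le\rho$. This average is within $2\rho$ of its value at $x=0$. Hence $\hh_N(1,0)-\hh_N(0,0)\to H(a)$ in probability.

Now take any sequence of initial conditions with $\hh_N(0,0)=0$, and let $T=1$. By \eqref{e.tight}, a subsequence of $\hh_N$ converges in law to a random Lipschitz function $h$. In a box $B(t-r,x;r)$, compare $\hh_N$ with the stationary process of slope $a$, using Proposition~\ref{p.stable} in both directions. Almost surely,
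\[
\min_{|y-x|\le2Lr}\{h(t-r,y)-a(y-x)\}\le h(t,x)-rH(a)\le\max_{|y-x|\le2Lr}\{h(t-r,y)-a(y-x)\}.
\]
This holds simultaneously for all rational $t,x,r,a$, and so for all values by continuity.

Let $w$ be smooth, and suppose that $h-w$ has a local maximum at an interior point $(t,x)$. Then $a:=\partial_xw(t,x)$ lies in $[-1,1]$. Letting $r\to0$ in the right inequality gives $\partial_tw\le H(\partial_xw)$ at $(t,x)$. At a local minimum, the left inequality gives the reverse. So $h$ is a viscosity solution, and $h(1)=\HL_1h(0)$. The sequence of initial conditions was arbitrary, which gives the uniformity.
\end{proof}

\end{document}
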